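\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator*{\res}{res}

\begin{document}

\title[The sixth and eighth moments on ${\rm GL}(3)$]{Asymptotics for the sixth and eighth moments of ${\rm GL}(3)$ $L$-functions: the level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blomer, Buttcane and Maga bounded the sixth moment of twisted $L$-functions for $\Gamma_0(N)\subseteq{\rm SL}_3(\Z)$, $N$ prime, by $N^{2+\eps}$. For the same family, with harmonic weights and with or without the twist, we prove the Keating--Snaith asymptotic formula for the sixth moment at the central point. We also prove it for the eighth moment, on any bounded piece of the critical line that is long compared with $1/\log N$.
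\end{abstract}

\maketitle

\section{Introduction}

In a family of $L$-functions of unitary type and conductor $C$, the $2k$-th moment is expected to be asymptotic to $g_ka_k(\log C)^{k^2}/(k^2)!$. Here $a_k$ is an Euler product, and the integers $g_k=1,2,42,24024,\ldots$ do not depend on the family \cite{CGh, CGo, KS}. The values $g_3$ and $g_4$ have been confirmed in very few cases. For Dirichlet $L$-functions, averaged over all moduli up to a given size, the sixth moment is evaluated in \cite{CIS, CLMR1}, and the eighth moment, with an extra average along the critical line, in \cite{CLMR2}. For $\Gamma_1(q)\subseteq {\rm SL}_2(\Z)$, Chandee and Li evaluated the sixth moment with such an average \cite{CL1} and bounded the eighth \cite{CL2}. In this paper we confirm both values for a family on ${\rm GL}(3)$.

\subsection{The sixth moment}
Let $N$ be a large prime, and let $\Gamma_0(N)\subseteq{\rm SL}_3(\Z)$ consist of the matrices whose last row is $(0,0,\ast)$ modulo $N$. Fix a compact set $\Omega\subseteq\mathfrak a^*_{\C}$ of spectral parameters, and a primitive character $\chi$ modulo $q_0\geq1$. Let $\mathcal F$ be the set of spherical cuspidal representations $\pi\subseteq L^2(\Gamma_0(N)\backslash\HH_3)$ of conductor $N$ with $\mu_\pi\in\Omega$. Blomer, Buttcane and Maga \cite[Theorem 1]{BBM} proved
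\begin{equation}\label{BBM}
\sum_{\pi\in\mathcal F}|L(1/2,\pi\times\chi)|^6\ll N^{2+\eps},
\end{equation}
provided that $q_0$ is prime and $\chi$ has order greater than $2$.

We put no condition on $\chi$, and in particular allow $\chi=1$. We assume that $\Omega$ is Weyl group invariant, that it meets the tempered spectrum $i\mathfrak a^*$ in a set of positive measure, and that its boundary meets $i\mathfrak a^*$ in a null set. Let $\omega_\pi$ be the harmonic weight of the Kuznetsov formula, defined in Section \ref{sec2}; it is of size $N^{-2}L(1,\pi,{\rm Ad})^{-1}$. Put
$$M_k(t)=\sum_{\pi\in\mathcal F}\omega_\pi|L(1/2+it,\pi\times\chi)|^{2k}\Big/\sum_{\pi\in\mathcal F}\omega_\pi$$
and
$$a_k(t)=\prod_p\Bigl(1-\frac1p\Bigr)^{k^2}\int_{{\rm SU}(3)}\bigl|\det\bigl(1-\chi(p)p^{-1/2-it}g\bigr)\bigr|^{-2k}dg,$$
with the Haar probability measure. The factors are $1+O(p^{-3/2})$, so $a_k$ is positive and continuous.

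\begin{theorem}\label{thm1}
For every fixed $t\in\R$, in particular for $t=0$, we have
$$M_3(t)\sim42\,a_3(t)\frac{(\log N)^9}{9!}$$
as $N\to\infty$ through the primes.
\end{theorem}

Apart from \eqref{BBM}, the closest results we know are the following. Second moments in this family are treated in \cite{Bl, WW}. Jana \cite{Ja} evaluated a second moment of ${\rm GL}(n)\times{\rm GL}(n)$ $L$-functions in the archimedean conductor aspect. Jana and Nunes \cite{JN} evaluated a mixed moment of the same degree in the level aspect. In these last two papers the fixed representations are cuspidal.

\subsection{The eighth moment}
The family has only $N^{2+o(1)}$ members, and the convexity bound is $N^{1/4+\eps}$. The eighth moment is therefore the last one whose expected size does not imply subconvexity.

\begin{theorem}\label{thm2}
Let $I=I_N$ be intervals in a fixed bounded set such that $|I|\log N\to\infty$. Then
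$$\int_IM_4(t)\,dt\sim24024\,\frac{(\log N)^{16}}{16!}\int_Ia_4(t)\,dt.$$
Moreover, for every fixed $t\in\R$ we have
\begin{equation}\label{twice}
M_4(t)\leq(2+o(1))\cdot24024\,a_4(t)\frac{(\log N)^{16}}{16!}.
\end{equation}
\end{theorem}

The interval need only be long compared with the mean spacing of the zeros, and there is no average over the level or the central character. Since $\omega_\pi\gg N^{-2-\eps}$ by \cite[(2.9)]{BBM} and $\sum\omega_\pi\asymp1$, the bound \eqref{twice} contains \eqref{BBM}, with $8$ in place of $6$.

We do not obtain an asymptotic formula for $M_4(0)$ itself; the obstacle is described in the remark in Section \ref{sec6}. The corresponding question for Dirichlet $L$-functions is left open in \cite{CLMR2}. Our error terms do not save a power of $N$, and no subconvexity bound follows.

\subsection{The method}
As in the proof of the Kuznetsov formula, we compute the inner product of two Poincar\'e series. However, we unfold only as far as a maximal parabolic subgroup, so that no ${\rm GL}(3)$ Kloosterman sums appear. This leads to the exponential sum $\sum d_k(n)\chi(n)e(n\alpha)$ near rational points, which we split into a polar part and a remainder.

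The remainder is bounded by counting overlaps, in the manner of \cite[Lemma 2.10, Theorem 3.2]{Iw} and \cite{Ve}, and by an eighth moment estimate for Dirichlet $L$-functions. Such an estimate is used in a similar way in \cite{CLMR2}, and a link between the ${\rm GL}(3)$ and ${\rm GL}(1)$ large sieves was found in \cite{Yo}. The polar part is evaluated by Poisson summation. The result is the diagonal minus the mass of the major arcs, an expression familiar from the variance of $d_k$ in arithmetic progressions \cite{HS, RS}. The poles of the Eisenstein spectrum, which are the reason for the twist in \eqref{BBM}, are cancelled by zeros of the weight function. This device is taken from \cite{BHM}.

Implied constants may depend on $\chi$, $\Omega$, $\eps$ and all fixed test functions. The small number $\eps$ may change from line to line, and $A$ is arbitrarily large.

\section{A mean value theorem for long Dirichlet polynomials}\label{sec2}

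We use the normalizations of \cite[Section 2]{BBM}. Points of $\HH_3$ are written as
$$z=\left(\begin{smallmatrix}1&x_2&x_3\\&1&x_1\\&&1\end{smallmatrix}\right)\left(\begin{smallmatrix}y_1y_2&&\\&y_1&\\&&1\end{smallmatrix}\right),\qquad dz=dx_1\,dx_2\,dx_3\,d^*y,\qquad d^*y=\frac{dy_1\,dy_2}{(y_1y_2)^3}.$$
Inner products on $(0,\infty)^2$ are taken with respect to $d^*y$, and $\Gamma_\infty$ is the group of integral unipotent upper triangular matrices. Let $\int_{(N)}d\varpi$ run over an orthonormal Hecke basis of the full spectrum of level $N$. If $\varpi$ has spectral parameter $\mu$ and $\tilde W_\mu$ is the Whittaker function \cite[(2.6)]{BBM}, then
\begin{equation}\label{four}
\int_{[0,1]^3}\varpi(z)e(-mx_1-nx_2)\,dx=\frac{\tilde A_\varpi(m,n)}{|mn|}\tilde W_\mu(|m|y_1,|n|y_2).
\end{equation}
For positive $m,n$ coprime to $N$ we have $\tilde A_\varpi(m,\pm n)=\tilde A_\varpi(1,1)A_\varpi(m,n)$ with the Hecke eigenvalues $A_\varpi(m,n)=\overline{A_\varpi(n,m)}$. We put
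$$\omega_\varpi=|\tilde A_\varpi(1,1)|^2,\qquad L^{(N)}(s,\varpi\times\chi)=\sum_{(n,N)=1}A_\varpi(n,1)\chi(n)n^{-s},$$
and $\omega_\pi$ is the weight of the newvector of $\pi$. Only generic forms play a role. Their parameters lie in the set $\mathcal U$ of $\mu$ such that $\|\Re\mu\|\leq5/14$ and $\bar\mu$ is a permutation of $-\mu$.

For $F\in C_c^\infty((0,\infty)^2)$ and $\mu\in\mathcal U$ let $\hat F(\mu)=\langle F,\tilde W_\mu\rangle$. The space of these transforms is closed under multiplication by symmetric polynomials in $\mu$, and by spherical transforms of smooth compactly supported functions. This follows by applying invariant differential and integral operators to $e(x_1+x_2)F(y_1,y_2)$. Hence $\hat F$ decays rapidly, and in upper bounds we can absorb a factor $(1+\|\mu\|)^{O(1)}$ by changing $F$. For large $N$ we have
\begin{equation}\label{planch}
\int_{(N)}\omega_\varpi|\hat F(\mu)|^2d\varpi=\|F\|^2=\int_{i\mathfrak a^*}|\hat F(\mu)|^2d_{\rm pl}\mu,
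\end{equation}
where $d_{\rm pl}\mu$ has an almost everywhere positive density. The first equality is \cite[Theorem 6, Lemma 3]{BBM}, and the second is the Whittaker--Plancherel formula \cite{GK}.

\begin{lemma}\label{eis}
There is $\delta>0$ such that for $0\leq k\leq4$ the Eisenstein series and the oldforms contribute $O(N^{-\delta}(1+|t|)^{O(1)})$ to
$$\int_{(N)}\omega_\varpi|\hat F(\mu)|^2|L^{(N)}(1/2+it,\varpi\times\chi)|^{2k}d\varpi.$$
\end{lemma}

\textbf{Proof.} We suppress polynomial factors in $\mu$ and $t$. The forms in question are listed in \cite[Section 1.4]{BC}. If $\varpi$ comes from level one, then $\omega_\varpi$ is $O(N^{-2})$ times the level one weight, so these forms contribute $O(N^{-2})$. Otherwise $\varpi$ is induced from a ${\rm GL}(2)$ newform $f$ of level $N$ and a parameter $r\in\R$, with $L$-function $L(s+ir,f\times\chi)L(s-2ir,\chi)$. Then
$$\omega_\varpi\ll N^{-2}L(1,f,{\rm Ad})^{-1}|L(1+3ir,f)|^{-2}\ll N^{-2+\eps}.$$
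The first bound is the usual formula for Whittaker coefficients of Eisenstein series (see \cite{BC} or \cite[Section 4]{JN}), and the second follows from \cite{HL, HR}. The spectral large sieve \cite{DI} gives $\sum_f|L(1/2+it,f\times\chi)|^4\ll N^{1+\eps}$, and $L(1/2+it,f\times\chi)\ll N^{1/4-\delta}$ by \cite[Theorem 1.1]{MV}. Together these prove the lemma.\\

From now on $k\in\{3,4\}$, unless stated otherwise. Let $\tau_d(m,n)$ be the multiplicative function of three variables, supported on $(dmn,q_0N)=1$, given at primes $p\nmid q_0N$ by the Schur polynomial
$$\tau_{p^l}(p^i,p^j)=s_{(l+i+j,\,l+i,\,l)}(1,\ldots,1)\qquad(k\text{ variables}).$$
Cauchy's identity gives
\begin{equation}\label{cauchy}
L^{(N)}(s,\varpi\times\chi)^k=\sum_{d,m,n}\frac{\tau_d(m,n)\chi(d^3m^2n)\overline{A_\varpi(m,n)}}{(d^3m^2n)^s}.
\end{equation}
On its support, $\tau_1(1,n)$ is the divisor function $d_k(n)$. By Weyl's dimension formula, $\tau_{p^l}(p^i,p^j)$ is a polynomial in $l,i,j$ of degree $k-1$ in $j$. Therefore
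\begin{equation}\label{Q}
Q_\nu(x):=(1-x)^k\sum_{j\geq0}\tau_{p^l}(p^i,p^{j+\nu})x^j
\end{equation}
is a polynomial of degree less than $k$, with coefficients $\ll(1+l+i+\nu)^{O(1)}$.

Fix a smooth real function $w$ supported in $[1/2,2]$ with $w(1/x)=w(x)$, and let $\tilde w$ be its Mellin transform. Put $\LL=\log(Nq_0^3)$, $u_0=k\LL/2$ and
$$P_\mu(s)=\prod_{j=1}^3\prod_{\pm,\pm}\bigl(s\pm\mu_j\pm\tfrac12\bigr)^4,\qquad\Lambda_\varpi(s)=L^{(N)}(\tfrac12+s,\varpi\times\chi)^kP_\mu(s)\tilde w(s)e^{u_0s}.$$
For $\mu\in\mathcal U$ the polynomial $P_\mu$ is even, has real coefficients, and does not vanish in $|\Re s|<1/7$. It makes $\Lambda_\varpi$ entire for all $\varpi$, including the Eisenstein series. Define
\begin{equation}\label{phi}
\phi_\varpi(u)=\int_{(2)}\Lambda_\varpi(s)e^{(u-u_0)s}\frac{ds}{2\pi i},\qquad B_V(t)=\int_\R V\Bigl(\frac u\LL\Bigr)\phi_\varpi(u)e^{-it(u-u_0)}du.
\end{equation}
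Then $\phi_\varpi(u)$ is a Dirichlet polynomial of length $\asymp e^u$, which vanishes for $u\leq-1$, and $B_V(t)$ is the part of $\Lambda_\varpi(it)$ selected by $V$. For a function $Y$ on the cuspidal spectrum of conductor $N$ we write
$$\E\,Y=\sum_\pi\omega_\pi|\hat F(\mu_\pi)|^2Y(\pi),\qquad\text{and we put}\qquad\mathcal H(t)=|\tilde w(it)|^2\int_{i\mathfrak a^*}|\hat F(\mu)P_\mu(it)|^2d_{\rm pl}\mu.$$
Finally let
$$\gamma_k(c)=\frac{c^{k^2-1}}{(k^2-1)!}-\delta_{c>1}\res_{s=0}\frac{\Pi_k(s)e^{(c-1)s}}{s^{k^2}},$$
where
$$\Pi_3(s)=3+3s^2-s^3+\tfrac14s^4,\qquad\Pi_4(s)=4+6s^2-4s^3+\tfrac{11}6s^4-\tfrac13s^5+\tfrac1{36}s^6.$$
On $[0,2]$ this is the piecewise polynomial of \cite{CGo, KRRR}. Termwise integration gives
\begin{equation}\label{constants}
\begin{split}
9!\int_0^{3/2}\gamma_3(c)\,dc&=2^{-9}(19683-3-864+4032-12096)=21,\\
16!\int_0^2\gamma_4(c)\,dc&=65536-4-1440+13440-80080+174720-160160=12012.
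\end{split}
\end{equation}

\begin{theorem}\label{thm3}
{\rm (a)} For all $u\in\R$ we have $\E|\phi(u)|^2\ll\LL^{k^2-1/2}(1+e^u/N^2)^3$.\\
{\rm (b)} Let $c_1,c_2\geq0$ with $c_1+c_2+\max(c_1,c_2)\leq6$. For $i=1,2$ let $V_i$ be a fixed real function of bounded variation supported in $[-1,c_i]$. Then, uniformly in $t\in\R$,
$$\E\,B_{V_1}(t)\overline{B_{V_2}(t)}=a_k(t)\mathcal H(t)\LL^{k^2}\int_0^2V_1(c)V_2(c)\gamma_k(c)\,dc+O(\LL^{k^2-1/2}).$$
\end{theorem}

The proof occupies the next three sections.

\section{Weight functions}

Write $P_\mu(s)=\sum_lp_l(\mu)s^l$, choose $F_l$ with $\hat F_l=p_l\hat F$, and put
$$W(y_1,y_2,x)=\sum_lF_l(y_1,y_2)\Bigl(-x\frac d{dx}\Bigr)^lw(x).$$
This function is smooth and compactly supported in $(0,\infty)^3$, and
\begin{equation}\label{What}
\hat W(\mu,s):=\int_0^\infty\langle W(\cdot,x),\tilde W_\mu\rangle x^{s-1}dx=\hat F(\mu)P_\mu(s)\tilde w(s).
\end{equation}
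For $0\leq j\leq3$, points $\zz,\ww$ in the upper half plane $\HH$ and $v,\theta>0$ we define
\begin{equation}\label{Phi}
\begin{split}
\mathcal W_j(\zz,v)&=\int_\R\chi({\rm sgn}\,x)\frac{(\log|x|)^j}{|x|^{3/2}}e\bigl(x\Re(-1/\zz)\bigr)W\bigl(v|\zz|,|x|\Im(-1/\zz),|x|\bigr)dx,\\
\Phi_j(-1/\ww,\theta)&=\int_\R e(x\Re\ww)\,\mathcal W_j\bigl(x+i\sqrt{\theta/\Im\ww},\Im\ww\bigr)dx.
\end{split}
\end{equation}

\begin{lemma}\label{arch}
The function $\Phi_j(-1/\ww,\theta)$ is supported on $\Im\ww\gg1$, $\theta\asymp(\Im\ww)^{-3}$, and together with all its derivatives it is $O(|\ww|^{-A})$. In particular, $\Phi_j(\zz,\theta)$ has bounded support, and together with all its derivatives it is $O((\theta\,\Im\zz)^A)$.
\end{lemma}

\textbf{Proof.} On the support of $\mathcal W_j$ we have $\Im(-1/\zz)\asymp1$ and $v\asymp1/|\zz|\asymp1+|\Re(1/\zz)|$, hence $\Im\zz\asymp v^{-2}$. This gives the support of $\Phi_j$. Each derivative of $\mathcal W_j$ costs a factor $v^{O(1)}$, and each integration by parts in $x$ gains a factor $v$. So $\mathcal W_j$ and its derivatives are $O(v^{-A})$, which is the decay in $\Im\ww$. Integration by parts in the second integral gives the decay in $\Re\ww$. For the last claim, note that $\Im(-1/\ww)\gg|\ww|^{-2}$ and $\theta\gg|\ww|^{-3}$ on the support.\\

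The next lemma passes between additive and multiplicative characters of $\R$ without loss.

\begin{lemma}\label{transfer}
Let $\mathfrak m$ be a complex measure supported in a fixed compact subset of $(0,\infty)$. Put $\hat{\mathfrak m}(\xi)=\int e(\xi x)\,d\mathfrak m$ and $\tilde{\mathfrak m}(t)=\int x^{-1/2-it}d\mathfrak m$. Then for $T\geq1$
$$\int_{-T}^T|\hat{\mathfrak m}(\xi)|^2d\xi\ll\int_\R|\tilde{\mathfrak m}(t)|^2(1+|t|/T)^{-10}dt,$$
and the same holds with $\hat{\mathfrak m}$ and $\tilde{\mathfrak m}$ interchanged.
\end{lemma}

\textbf{Proof.} Let $U\in C_c^\infty(0,\infty)$ be real and equal to $1$ on the compact set, and put $\kappa(\xi,t)=\int U(x)e(\xi x)x^{-1/2+it}dx$. Then $\hat{\mathfrak m}=\frac1{2\pi}\int\tilde{\mathfrak m}\,\kappa\,dt$ and $\tilde{\mathfrak m}=\int\hat{\mathfrak m}\,\bar\kappa\,d\xi$. By Plancherel, $\kappa$ is the kernel of a bounded operator on $L^2(\R)$. Integration by parts gives $\kappa\ll(1+|\xi|+|t|)^{-A}$ unless $1+|\xi|\asymp1+|t|$. We split the integrals at a large multiple of $T$, and use the operator bound on the inner part and Cauchy--Schwarz on the outer part.

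\section{Exponential sums}

\subsection{Mean values over Dirichlet characters}
We use twice the following standard fact:
\begin{equation}\label{lattice}
\text{a symmetric convex set in $\R^2$ of area $\mathfrak A$ contains $O(1+\mathfrak A)$ primitive lattice points.}
\end{equation}
For a function $D_\psi(t)$ of a primitive character $\psi$ and a real number $t$ we write
$$\|D\|_Q^2=\sum_q\frac q{\varphi(q)}\sumstar_{\psi\,({\rm mod}\,q)}\int_{q(1+|t|)\leq Q}|D_\psi(t)|^2dt.$$
The following form of Gallagher's inequality \cite{Ga} avoids the loss of a logarithm.

\begin{lemma}\label{sieve}
If $D_\psi(t)=\sum_{L<n\leq2L}\alpha(n)\psi(n)n^{-it}$, then $\|D\|_Q^2\ll(Q^2+L)\|\alpha\|^2$.
\end{lemma}

\textbf{Proof.} Let $S(x)=\sum\alpha(n)(n/L)^{1/2}e(nx)$. Apply Lemma \ref{transfer} with $T=Q/q$ to a sum of point masses at the numbers $n/L$, and pass to additive characters by means of Gau{\ss} sums. This gives
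$$\|D\|_Q^2\ll L\int_0^1|S(x)|^2\sum_{q\leq Q}\sum_{\substack{a\in\Z\\(a,q)=1}}\Bigl(1+\frac LQ|qx-a|\Bigr)^{-10}dx.$$
The double sum is $O(1+Q^2/L)$ by \eqref{lattice}.\\

The next lemma is where the restriction $k\leq4$ enters. Its proof follows Ramachandra \cite{Ra}. Here and in Lemma \ref{arcs}, $U$ ranges over a bounded subset of $C_c^\infty(0,\infty)$.

\begin{lemma}\label{dirichlet}
For $M>0$ let $D_\psi(t;M)=\frac1{2\pi i}\int_{(0)}L(\frac12+it+s,\psi)^k\tilde U(s)M^sds$. Then for $Q\geq1$, uniformly in $M$,
$$\|D(\,\cdot\,;M)\|_Q^2\ll Q^2(\log2Q)^{k^2-1}.$$
\end{lemma}

\textbf{Proof.} It suffices to treat the range $Q/2<q(1+|t|)\leq Q$. If $M\leq Q^2$, we move the contour to the right. We obtain $\sum d_k(n)\psi(n)n^{-1/2-it}U(n/M)$ and, for $q=1$, a residue of size $O(Q^{-A})$. Lemma \ref{sieve} gives the claim.

If $M>Q^2$, we move to $\Re s=-1$, apply the functional equation, and split the dual series into dyadic blocks $L<n\leq2L$. The factor in the functional equation of the $k$-th power is holomorphic and $\ll Q^{-k\Re s}(1+|s|)^{O(1)}$ in $-1\leq\Re s\leq1/4$. Put $L_0=Q^k/M\leq Q^2$, and move the blocks with $L\leq L_0$ to $\Re s=1/4$. By Minkowski's inequality and Lemma \ref{sieve}, the norm is
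$$\ll\sum_L\min\bigl((L/L_0)^{1/4},L_0/L\bigr)(Q+L^{1/2})(\log4L)^{(k^2-1)/2}\ll Q(\log2Q)^{(k^2-1)/2}.$$

\subsection{Major arcs}
From here until the end of Section \ref{sec5}, the parameters $d,m,q,Q,X,M,1/M$ are at most $N^{O(1)}$.

For a character $\psi$ modulo $q$ let $G_\psi(n)=\sum_{b\,({\rm mod}\,q)}\psi(b)e(bn/q)$. For $(a,q)=1$ we have
\begin{equation}\label{decomp}
\sum_n\frac{\tau_d(m,n)\chi(n)e(an/q)}{n^s}=\frac1{\varphi(q)}\sum_{\psi\,({\rm mod}\,q)}\bar\psi(a)E_\psi(s),\qquad E_\psi(s)=\sum_n\frac{\tau_d(m,n)\chi(n)G_\psi(n)}{n^s}.
\end{equation}
Let $\psi$ be induced by the primitive character $\psi^*$ modulo $q^*$, write $q=q^*\ell$, and let $\psi'$ be the primitive character inducing $\chi\overline{\psi^*}$. By M\"obius inversion
$$G_\psi(n)=G_{\psi^*}(1)\sum_{f\mid(n,\ell)}f\,\mu(\ell/f)\psi^*(\ell/f)\overline{\psi^*}(n/f).$$
Together with \eqref{Q} this shows
\begin{equation}\label{Epsi}
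E_\psi(s)=G_{\psi^*}(1)L(s,\psi')^k\sum_n\frac{c_\psi(n)}{n^s},\qquad|c_\psi(n)|\leq c(n),\qquad\sum_n\frac{c(n)}{n^{1/2}}\ll\ell^{1/2}(dm\ell)^\eps,
\end{equation}
where $c(n)$ has finite support and does not depend on $\psi^*$.

Thus a pole occurs only for $\psi^*=\chi$. In this case we write $G_q$ for $G_\psi$ and $q=q_0q_1$. We have $E_\psi=0$ unless $(q_0,q_1)=1$, and then
\begin{equation}\label{gauss}
G_q(n)=G_\chi(1)\chi(q_1)\bar\chi(n)r_{q_1}(n)\ll(q,n)
\end{equation}
with the Ramanujan sum $r_{q_1}$. Hence the residue at $s=1$ of $x^{s-1}$ times \eqref{decomp} is $\bar\chi(a)R^0_{m,q}(x)$, where $R^0_{m,q}=0$ if $q_0\nmid q$, and
\begin{equation}\label{R}
R^0_{m,q_0q_1}(x)=\frac{G_\chi(1)\chi(q_1)}{\varphi(q_0q_1)}\res_{z=0}x^zE_{m,q_1}(z),\qquad E_{m,q_1}(z)=\sum_n\frac{\tau_d(m,n)r_{q_1}(n)}{n^{1+z}}.
\end{equation}
We put $R_{m,q}=\delta_{N\nmid q}R^0_{m,q}$, and for given $X\geq1/2$ we expand
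$$R_{m,q}(Xx/m^2)=\sum_{j<k}R^{(j)}_{m,q}(\log x)^j.$$

We write $\bb\geq1$ for a multiplicative function, not always the same, with
$$\bb(p)=k-1+O\bigl(\LL^{-1}\log p+p^{-\eps}\bigr),\qquad\bb(p^\nu)\ll\nu^{O(1)}.$$
By Shiu's theorem \cite{Sh},
\begin{equation}\label{shiu}
\sum_{g\leq G}\bb(g)^2\ll G\LL^{k^2-2k}\qquad(G\leq N^{O(1)}).
\end{equation}

\begin{lemma}\label{Rbound}
We have $R^{(j)}_{m,q}\ll(dm)^\eps\LL^{k-1}\bb(q)/q$.
\end{lemma}

\textbf{Proof.} Let $p\nmid q_0N$ and $p^\nu\parallel q_1$. The Euler factor at $p$ of $E_{m,q_1}(z)/\zeta(1+z)^k$ is $Q_0(p^{-1-z})$ if $\nu=0$, and otherwise
\begin{equation}\label{local}
p^{-\nu z}Q_\nu(p^{-1-z})-p^{-(\nu-1)z}Q_{\nu-1}(p^{-1-z}).
\end{equation}
If $p\nmid dm$, this factor is $1$ for $\nu=0$ and $kp^{-z}-1+O(p^{-1-2\Re z})$ for $\nu=1$. Now estimate the residue trivially on the circle $|z|=1/\LL$.

\begin{lemma}\label{arcs}
Let $S(\alpha)=\sum_n\tau_d(m,n)\chi(n)U(n/M)e(n\alpha)$ and $S_q(\beta)=\int R_{m,q}(x)U(x/M)e(x\beta)\,dx$. Then for $Q\geq1$
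$$\sum_{q\leq Q}\sumstar_{a\,({\rm mod}\,q)}\int_{|\beta|\leq\frac Q{qM}}\Bigl|S\Bigl(\frac aq+\beta\Bigr)-\bar\chi(a)S_q(\beta)\Bigr|^2d\beta\ll(dm)^\eps Q^2\LL^{k^2-1}\Bigl(1+\frac M{N^3}\Bigr).$$
\end{lemma}

\textbf{Proof.} We first replace $R$ with $R^0$. We have $|R^0_{m,Nq}|=|R_{m,q}|/(N-1)$. By Plancherel and Lemma \ref{Rbound} the cost is
$$\ll\delta_{Q\geq N}\frac MN\Bigl(\frac{dmQ}N\Bigr)^\eps\LL^{2k-2},$$
which is admissible.

The difference in the integrand is now $\hat{\mathfrak m}(M\beta)$ for a measure $\mathfrak m$ on the support of $U$. Since exactly the polar term has been subtracted, Mellin inversion gives
$$\tilde{\mathfrak m}(t)=\frac{M^{1/2+it}}{\varphi(q)}\sum_{\psi\,({\rm mod}\,q)}\bar\psi(a)\int_{(0)}E_\psi(\tfrac12+it+s)\tilde U(s)M^s\frac{ds}{2\pi i}.$$
By Lemma \ref{transfer} with $T=Q/q$, orthogonality in $a$ and \eqref{Epsi}, the left hand side is
$$\ll\sum_{\ell\leq Q}\frac1{\varphi(\ell)}\sum_{q^*\leq Q/\ell}\frac{q^*}{\varphi(q^*)}\sumstar_{\psi^*\,({\rm mod}\,q^*)}\int_\R\Bigl(\sum_n\frac{c(n)}{n^{1/2}}\Bigl|D_{\psi'}\Bigl(t;\frac Mn\Bigr)\Bigr|\Bigr)^2\Bigl(1+\frac{q^*|t|}{Q/\ell}\Bigr)^{-10}dt.$$
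The map $\psi^*\mapsto\psi'$ is injective and changes the conductor by a bounded factor. Minkowski's inequality and Lemma \ref{dirichlet} therefore give the bound $\sum_\ell(dm\ell)^\eps(Q/\ell)^2\LL^{k^2-1}$, as desired.

\subsection{The main term}
A dash on $R$ or $E$ means that $d$ is replaced by $d'$. With $p^l\parallel d$ and $p^{l'}\parallel d'$ let
$$a(d,d')=\prod_p\Bigl(1-\frac1p\Bigr)^{k^2}\sum_{i,j\geq0}\frac{\tau_{p^l}(p^i,p^j)\tau_{p^{l'}}(p^i,p^j)}{p^{2i+j}}\ll(dd')^\eps.$$
Cauchy's identity and the orthonormality of the characters of ${\rm SU}(3)$ give
\begin{equation}\label{ak}
\sum_{d,d'}\frac{\chi(d)^3\bar\chi(d')^3a(d,d')}{d^{3/2+3it}d'^{\,3/2-3it}}=a_k(t)+O(1/N).
\end{equation}

\begin{lemma}\label{mainterm}
Let $X\geq1/2$, and let $K$ be supported on $x\asymp X$ with $x^jK^{(j)}(x)\ll_j1$. Put
$$\mathcal D=\sum_{m,n}\frac{\tau_d(m,n)\tau_{d'}(m,n)}{m^2n}K(m^2n),\qquad\mathcal M=\sum_{mq\leq X/N}\frac{\varphi(q)}{m^2}\int_0^\infty R_{m,q}(x)\overline{R'_{m,q}(x)}K(m^2x)\frac{dx}x.$$
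Then
$$\mathcal D-\mathcal M=a(d,d')\LL^{k^2-1}\gamma_k\Bigl(\frac{\log X}\LL\Bigr)\int_0^\infty K(x)\frac{dx}x+O\bigl((dd')^\eps\LL^{k^2-2}\bigr).$$
\end{lemma}

\textbf{Proof.} The Dirichlet series belonging to $\mathcal D$ is $\zeta(1+s)^{k^2}$ times an Euler product which is $O((dd')^\eps)$ in $\Re s\geq-1/4$ and equals $a(d,d')$ at $s=0$. This gives the first term of $\gamma_k$.

Since $\gamma_k$ is Lipschitz on bounded sets, we may assume $Y:=X/(q_0N)\geq1$ when treating $\mathcal M$. Substitute $x\mapsto x/m^2$. By \eqref{R}, the sum over $mq_1\leq Y$ has the generating series $\res_{z=z'=0}x^{z+z'}\mathcal Z(z,z',s)$, where
$$\mathcal Z(z,z',s)=\frac{q_0}{\varphi(q_0)}\sum_{(mq_1,q_0N)=1}\frac{E_{m,q_1}(z)E'_{m,q_1}(z')}{m^{2+2z+2z'}\varphi(q_1)(mq_1)^s}.$$
Let $|z|,|z'|\leq1/100$ and $\Re s\geq-1/100$. By \eqref{local}, the Euler factor at $p\nmid dd'q_0N$ is
$$1+\frac k{p^{1+z}}+\frac k{p^{1+z'}}+\frac{(kp^{-z}-1)(kp^{-z'}-1)}{p^{1+s}}+O(p^{-3/2}).$$
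Hence
$$\mathcal Z(z,z',s)=\frac{\zeta(1+z)^k\zeta(1+z')^k\zeta(1+s+z+z')^{k^2}\zeta(1+s)}{\zeta(1+s+z)^k\zeta(1+s+z')^k}\mathcal A(z,z',s),$$
where $\mathcal A$ is holomorphic and $O((dd')^\eps)$ in this region. The elementary identity
$$\sum_{\nu\geq0}\frac{r_{p^\nu}(p^j)r_{p^\nu}(p^{j'})}{\varphi(p^\nu)}=\delta_{j=j'}\frac{p^j}{1-1/p}$$
shows that $\mathcal A(0,0,0)=a(d,d')$.

The residue in $z,z'$ involves at most $2k-2\leq(k-1)^2$ differentiations, so it contains no negative power of $\zeta(1+s)$. Perron's formula therefore evaluates the sum over $mq_1\leq Y$ as
$$\res_{s=0}\,\res_{z=z'=0}x^{z+z'}\mathcal Z(z,z',s)\frac{Y^s}s+O\bigl((dd')^\eps\LL^{2k-2}\bigr).$$
We compute on the circles $|z|=|z'|=1/\LL$, $|s|=3/\LL$ and replace each factor by its leading term. Up to an admissible error we obtain $a(d,d')\LL^{k^2-1}$ times
$$\res_{s=0}\,\res_{z=z'=0}\frac{(s+z)^k(s+z')^k\,e^{cS-s}}{(zz')^kS^{k^2}s^2},\qquad S=s+z+z',\quad c=\frac{\log X}\LL.$$
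Since $(s+z)(s+z')=sS+zz'$, the binomial theorem and integration by parts in $s$ show that this equals
$$\sum_{j=1}^k\binom kj\frac1{(j-1)!^2}\res_{s=0}\Bigl(s^{j-k^2}e^{cs}\frac{d^{2j-2}}{ds^{2j-2}}\bigl(s^{j-2}e^{-s}\bigr)\Bigr)=\res_{s=0}\frac{\Pi_k(s)e^{(c-1)s}}{s^{k^2}}.$$
This is the second term of $\gamma_k$.

\section{Proof of Theorem \ref{thm3}}\label{sec5}

\subsection{Setting up the Poincar\'e series}
For $X\geq1/2$ let $\Theta=\sum_{m\geq1}\Theta_m$ with
$$\Theta_m(z)=\sum_{n\neq0}\frac{\tau_d(m,|n|)\chi(m^2|n|)}{m^2|n|^{3/2}}e(mx_1+nx_2)W\Bigl(my_1,|n|y_2,\frac{m^2|n|}X\Bigr),$$
and put $\mathcal P_{d,X}(z)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(N)}\Theta(\gamma z)$. For $X<1/2$ these functions vanish. By unfolding, \eqref{four}, \eqref{cauchy} and \eqref{What},
\begin{equation}\label{spectral}
\begin{split}
\sum_d\frac{\chi(d)^3}{d^{3/2}}\langle\mathcal P_{d,e^u/d^3},\varpi\rangle&=2\overline{\tilde A_\varpi(1,1)}\int_{(2)}L^{(N)}(\tfrac12+s,\varpi\times\chi)^k\hat W(\mu,s)e^{us}\frac{ds}{2\pi i}\\
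&=2\overline{\tilde A_\varpi(1,1)}\hat F(\mu)\phi_\varpi(u).
\end{split}
\end{equation}
Objects formed with a second pair $d',X'$ carry a dash. We assume $X\leq X'$ and put
$$Z=\frac{X^{1/3}X'^{\,2/3}}{N^2},\qquad K(x)=\langle W(\cdot,x/X),W(\cdot,x/X')\rangle.$$
With $\mathcal D$ and $\mathcal M$ as in Lemma \ref{mainterm}, our goal is the formula
\begin{equation}\label{goal}
\tfrac14\langle\mathcal P,\mathcal P'\rangle=\mathcal D-\mathcal M+O\Bigl((dd')^\eps\bigl(\LL^{k^2-1/2}Z^{1/2}(1+Z)^2+\LL^{k^2-2}(X/X')^{1/12}\bigr)\Bigr).
\end{equation}

We need two copies of ${\rm SL}_2(\Z)$. Write $z_j=x_j+iy_j$. A matrix $\gamma=\left(\begin{smallmatrix}a&\ast\\q&b\end{smallmatrix}\right)$ in the upper left corner acts by
\begin{equation}\label{upper}
x_1\mapsto qx_3+bx_1,\qquad z_2\mapsto\gamma z_2,\qquad y_1\mapsto y_1|qz_2+b|,
\end{equation}
and it preserves $y_1^2y_2$. For the lower right corner we use the coordinates
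$$\xi=(\xi_1,\xi_2)=(x_2,x_3-x_1x_2),\qquad z_1,\qquad\rho=y_1y_2^2.$$
A matrix $\sigma$ in this corner acts by $(\xi,z_1,\rho)\mapsto(\xi\sigma^{-1},\sigma z_1,\rho)$. We have $dz=d\xi\,d^*z_1\,d\rho/(2\rho^2)$, where $d^*z_1$ is the hyperbolic measure. The matrix $\iota={\rm diag}(1,-1,-1)$ acts by $\xi\mapsto-\xi$ and fixes $\Theta$.

Let $\Gamma_P\subseteq{\rm SL}_3(\Z)$ be the group of matrices with last row $(0,0,1)$, and put
$$\Psi(z)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_P}\Theta(\gamma z).$$
This is a sum over coprime pairs $(q,b)$ as in \eqref{upper}. The cosets $\Gamma_P\backslash\Gamma_0(N)$ correspond to the possible last rows, on which $\Gamma_P$ acts from the right. We unfold $\langle\mathcal P,\mathcal P'\rangle$ and sort the rows into orbits.

The two rows $(0,0,\pm1)$ contribute
$$2\int_{\Gamma_\infty\backslash\HH_3}\Theta\overline{\Psi'}\,dz=2\int_{\Gamma_\infty\backslash\HH_3}\Theta\overline{\Theta'}\,dz=4\mathcal D,$$
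because the integral over $x_1,x_3$ forces $(q,b)=(0,1)$. The other orbits are represented by $(0,D,b)$ with $D>0$, $N\mid D$ and $b\in(\Z/D\Z)^*$. Their stabilizer is the group of integral translations of $\xi$. Hence
\begin{equation}\label{unfold}
\langle\mathcal P,\mathcal P'\rangle=4\mathcal D+\Sigma(\Psi,\Psi'),
\end{equation}
where for functions $\Xi,\Xi'$ invariant under $\Gamma_\infty$ and $\iota$ we write
\begin{equation}\label{Sigma}
\Sigma(\Xi,\Xi')=\sum_{\substack{D>0\\N\mid D}}\ \sumstar_{b\,({\rm mod}\,D)}\int_0^\infty\int_\HH\int_{[0,1]^2}\Xi(z)\overline{\Xi'(\sigma z)}\,d\xi\,d^*z_1\frac{d\rho}{2\rho^2},\qquad\sigma=\begin{pmatrix}\ast&\ast\\D&b\end{pmatrix}.
\end{equation}

\subsection{The polar part}
The approximation to $\Theta_m$ on the arc about $a/q$ is
$$\Theta_{m,a/q}(z)=\chi(m)^2\bar\chi(a)\int_\R\frac{\chi({\rm sgn}\,x)R_{m,q}(|x|)}{m^2|x|^{3/2}}e\Bigl(mx_1+x\Bigl(x_2-\frac aq\Bigr)\Bigr)W\Bigl(my_1,|x|y_2,\frac{m^2|x|}X\Bigr)dx.$$
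The terms $q<0$ of $\Psi(z)$ are the terms $q>0$ of $\Psi(\iota z)$. Accordingly we define
$$\Psi^\sharp(z)=\sum_m\sum_{\substack{q>0\\(q,b)=1}}\bigl(\Theta_{m,a/q}(\gamma z)+\Theta_{m,a/q}(\gamma\iota z)\bigr),\qquad\Psi^\flat=\Psi-\Psi^\sharp.$$
The sums are locally finite. Both functions are supported on $y_1^2y_2\asymp1/X$ and $y_2\ll X$, hence on $\rho\ll X$.

Put $c=mq$. Since $\gamma z_2-a/q=-1/(q^2(z_2+b/q))$, the substitution $x\mapsto Xx/m^2$ gives
$$\Theta_{m,a/q}(\gamma z)=\frac{\chi(m^2b)}{mX^{1/2}}e\Bigl(c\xi_2+cx_1\Bigl(\xi_1+\frac bq\Bigr)\Bigr)\sum_{j<k}R^{(j)}_{m,q}\mathcal W_j\Bigl(\frac{c^2}X\Bigl(z_2+\frac bq\Bigr),\frac{Xy_1}c\Bigr).$$
We apply Poisson summation to $b$ in residue classes modulo $q$. By \eqref{Phi} the result is
\begin{equation}\label{sharp}
\Psi^\sharp(z)=\sum_\pm\sum_{c\geq1}\sum_{r\in\Z}e\bigl(\pm(r\xi_1+c\xi_2)\bigr)\sum_{j<k}C_j(r,c)\,\Phi_j\Bigl(\frac{-c}{X(z_1-r/c)},\frac{\rho c^3}X\Bigr),
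\end{equation}
where
$$C_j(r,c)=\frac{X^{1/2}}{c^2}\sum_{mq=c}\frac{\chi(m)^2}mR^{(j)}_{m,q}G_q(r).$$
In particular $\Psi^\sharp$ and $\Psi^\flat$ are invariant under $\Gamma_\infty$ and $\iota$.

Write $r=gr_0$ and $c=gf$ with $(r_0,f)=1$. By \eqref{gauss}, $C_j(r,c)$ vanishes unless $q_0\mid f$ and $(c/q_0,q_0N)=1$. We also have $G_q(r)\ll\min(q,g)\leq g(f/m)^{2\eps}$. So \eqref{gauss} and Lemma \ref{Rbound} give
\begin{equation}\label{C}
C_j(gr_0,gf)=\bar\chi(r_0)C_j(g,gf)\ll(df)^\eps\LL^{k-1}\frac{X^{1/2}\bb(g)}{g^2f^3}.
\end{equation}

\subsection{Bounding the remainder terms}
Let $\Xi\in\{\Psi^\sharp,\Psi^\flat\}$ and $\Xi'\in\{\Psi'^\sharp,\Psi'^\flat\}$, and restrict \eqref{Sigma} to $T\leq\rho<2T$. On the support of $\Xi$ we then have
$$y_1\asymp(X^2T)^{-1/3},\qquad y_2\asymp Y:=(XT^2)^{1/3}.$$
Put
$$\lambda_0=(X'/X)^{1/3}\geq1,\qquad H=(XX'T)^{1/3}/N.$$
If the integrand is non-zero, then $|Dz_1+b|^2=\Im z_1/\Im\sigma z_1\asymp\lambda_0^2$, and hence $D\ll NH$. Thus $H\gg1$, and only $O(\LL)$ dyadic values of $T$ occur.

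For $\lambda>0$ let $n_\lambda(z_1)$ be the number of coprime pairs $(D,b)\in\Z^2$ with $N\mid D$, $0<D\ll NH$ and $|Dz_1+b|\ll\lambda$. Define
$$\mathcal N_\lambda(\Xi)=\int_{\substack{\Gamma_\infty\backslash\HH_3\\T\leq\rho<2T}}|\Xi(z)|^2n_\lambda(z_1)\,dz.$$
We apply the Cauchy--Schwarz inequality to \eqref{Sigma} and substitute $z\mapsto\sigma^{-1}z$ in the second factor. The dyadic piece of $\Sigma(\Xi,\Xi')$ is then at most
\begin{equation}\label{CS}
\mathcal N_{\lambda_0}(\Xi)^{1/2}\mathcal N_{1/\lambda_0}(\Xi')^{1/2}.
\end{equation}

\begin{lemma}\label{mass}
For every $\lambda>0$ we have
$$\mathcal N_\lambda(\Psi^\flat)\ll d^\eps\LL^{k^2-1}\frac{1+H\lambda}Y\Bigl(1+\frac X{N^3}\Bigr),\qquad\mathcal N_\lambda(\Psi^\sharp)\ll d^\eps\LL^{k^2-2}H\lambda,$$
and similarly for the dashed functions.
\end{lemma}

\textbf{Proof.} By \eqref{lattice}, applied to the pairs $(D/N,b)$, we have $n_\lambda\ll1+H\lambda$. For the first claim it remains to bound the $L^2$-mass of $\Psi^\flat$ on $y_2\asymp Y$. By \eqref{upper}, terms with different $(m,q,b)$ are orthogonal with respect to $x_1,x_3$. The terms $q=0$ occur only if $Y\ll1$, and by \eqref{Q} their mass is
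$$\ll\sum_{m^2n\asymp X}\frac{\tau_d(m,n)^2}{m^2n}\ll d^\eps\LL^{k^2-1}.$$
In the other terms we substitute $z\mapsto\gamma^{-1}z$ and obtain
$$2\sum_m\sum_{q\geq1}\ \sumstar_{a\,({\rm mod}\,q)}\int_{y_2/|qz_2-a|^2\asymp Y}|\Theta_m(z)-\Theta_{m,a/q}(z)|^2dx_2\,d^*y.$$
Here $y_1\asymp1/m$ and $y_2\asymp1/M$ with $M=X/m^2$. The condition on $z_2$ implies $q\leq Q$ and $|x_2-a/q|\leq Q/(qM)$ for some $Q\asymp(M/Y)^{1/2}$. For fixed $y_1,y_2$ we apply Lemma \ref{arcs} to each sign of $n$. The coefficients carry a factor $m^{-2}M^{-3/2}$, and the $d^*y$-volume is $O(m^2M^2)$. So the last display is
$$\ll\sum_m(dm)^\eps\frac{Q^2}{m^2M}\LL^{k^2-1}\Bigl(1+\frac X{N^3}\Bigr)\ll\frac{d^\eps\LL^{k^2-1}}Y\Bigl(1+\frac X{N^3}\Bigr).$$

For the second claim we apply Parseval to \eqref{sharp}. We unfold, so that $r_0$ runs modulo $f$ and $z_1$ over $\HH$, and we write $z_1=r_0/f+c\ww/X$. By Lemma \ref{arch} we have $\Im\ww\gg1$. Hence $|Dz_1+b|\ll\lambda$ implies
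$$|Dr_0+bf|\ll\lambda f|\ww|.$$
The integer on the left is non-zero, since $N\mid D$ and $N\nmid bf$. For fixed $D$ it is a multiple of $(D,f)$, and it takes each value at most $(D,f)$ times. Therefore $\sum_{r_0}n_\lambda(z_1)\ll H\lambda f|\ww|$. Put $\theta=T(gf)^3/X$. By Lemma \ref{arch}, \eqref{C} and \eqref{shiu},
$$\mathcal N_\lambda(\Psi^\sharp)\ll H\lambda\sum_{\substack{g,f\\\theta\ll1}}f\max_j|C_j(g,gf)|^2\frac{\theta^2}T\ll d^\eps\LL^{2k-2}H\lambda\sum_{\substack{g,f\\\theta\ll1}}\frac{\bb(g)^2\theta}{gf^{2-\eps}}\ll d^\eps\LL^{k^2-2}H\lambda.$$
This proves the lemma.\\

We have $1/Y=Z/H^2$, $1/Y'=Z/(\lambda_0H^2)$ and $X'/N^3\ll Z^{3/2}$. Apart from the factors $(dd')^\eps$, the powers of $\LL$, and a factor $1+Z^{3/2}$ for each $\flat$, the quantities $\mathcal N$ in \eqref{CS} are therefore bounded by
$$\Psi^\flat:\ \frac{\lambda_0Z}H,\qquad\Psi'^\flat:\ \frac Z{\lambda_0H},\qquad\Psi^\sharp:\ \lambda_0H,\qquad\Psi'^\sharp:\ \frac H{\lambda_0}.$$
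For $\Sigma(\Psi^\flat,\Psi'^\flat)$ the sum over dyadic $T$ converges geometrically and gives $\LL^{k^2-1}Z(1+Z^{3/2})$. Each mixed term gives $\LL^{k^2-3/2}Z^{1/2}(1+Z^{3/4})$ for each of the $O(\LL)$ values of $T$. We conclude that
\begin{equation}\label{reduce}
\Sigma(\Psi,\Psi')=\Sigma(\Psi^\sharp,\Psi'^\sharp)+O\bigl((dd')^\eps\LL^{k^2-1/2}Z^{1/2}(1+Z)^2\bigr).
\end{equation}

\subsection{The off-diagonal main term}
We insert \eqref{sharp} into \eqref{Sigma}. The integral over $\xi$ pairs the frequency $\binom rc$ of $\Psi^\sharp$ with the frequency $\sigma\binom rc$ of $\Psi'^\sharp$, and both have the same greatest common divisor $g$. Complete $\binom{r_0}f$ to a matrix $\kappa\in{\rm SL}_2(\Z)$ with last row $(f,b)$. Let $\kappa'=\pm\sigma\kappa$ have last row $(f',b')$ with $f'>0$.

The sum over $\sigma$ and $(r_0,f)$ becomes a sum over $f,f'\geq1$ and over pairs $(b,b')$ modulo $\Z\cdot(f,f')$, with $b$ coprime to $f$ and $b'$ coprime to $f'$. The condition on $\sigma$ says that $f'b-fb'=\pm D$ is a non-zero multiple of $N$. We substitute $z_1=\kappa\zz$ and use $\kappa\zz-r_0/f=-1/(f^2(\zz+b/f))$ and $\bar\chi(r_0)=\chi(b)$. This yields
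\begin{equation}\label{sharpsharp}
\Sigma(\Psi^\sharp,\Psi'^\sharp)=2\sum_{g,f,f'}\sum_{j,j'<k}C_j(g,gf)\overline{C'_{j'}(g,gf')}\sum_{l\neq0}\nu(Nl)\mathcal J\Bigl(\frac{Nl}{ff'}\Bigr).
\end{equation}
Here $\nu(l)$ is the sum of $\chi(b)\bar\chi(b')$ over the above classes of pairs with $f'b-fb'=l$, and
$$\mathcal J(y)=\int_0^\infty\int_\HH\Phi_j\Bigl(\frac{\zz+y}\Delta,\frac{g^2\rho}\Delta\Bigr)\overline{\Phi_{j'}\Bigl(\frac\zz{\Delta'},\frac{g^2\rho}{\Delta'}\Bigr)}d^*\zz\frac{d\rho}{2\rho^2},\qquad\Delta=\frac X{gf^3},\quad\Delta'=\frac{X'}{gf'^3}.$$
Only $gf,gf'\leq N^{O(1)}$ contribute, because $H\gg1$.

\begin{lemma}\label{zero}
If $\chi=1$, then $\int_\R\Phi_j(x+iy,\theta)\,dx=0$ for $0\leq j\leq3$ and all $y,\theta>0$.
\end{lemma}

\textbf{Proof.} The proofs of \eqref{unfold}, \eqref{reduce} and \eqref{sharpsharp} use only that $W$ is smooth and compactly supported. They also apply to $k=1$, where $\tau_d(m,n)=\delta_{d=m=1}\delta_{N\nmid n}$, if we replace all powers of $\LL$ with $\LL^{O(1)}$. We use them with $k=1$, with $X=X'=N^2$, and with $W(y_1,y_2,x)(\log x)^j$ in place of $W$. The last change turns $\Phi_0$ into $\Phi_j$.

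In this case $R_{1,q}=\delta_{q=1}(1-1/N)$, so only $g=f=f'=1$ occurs in \eqref{sharpsharp}. The sum over $l$ is a Riemann sum, and we obtain
$$\|\mathcal P\|^2=N\int_0^\infty\int_0^\infty\Bigl|\int_\R\Phi_j(x+iy,\theta)\,dx\Bigr|^2\frac{dy\,d\theta}{y^2\theta^2}+O(\LL^{O(1)}).$$
On the other hand, the first line of \eqref{spectral} holds with $\partial_s^j\hat W$ in place of $\hat W$. For $j\leq3$ this function still cancels all poles of $L^{(N)}(1/2+s,\varpi)$. We move the contour to $\Re s=0$ and use the convexity bound and \eqref{planch}. This gives $\|\mathcal P\|^2\ll N^{1/2+\eps}$. The double integral does not depend on $N$, so it vanishes.\\

We return to \eqref{sharpsharp}. The function $\nu$ has period $ff'$, and
$$\nu(0)=\delta_{f=f'}\varphi(f),\qquad\sum_{l\,({\rm mod}\,ff')}\nu(l)e\Bigl(\frac{hl}{ff'}\Bigr)=G_f(h)\overline{G_{f'}(h)}.$$
As $N\nmid ff'$, the right hand side is invariant under $h\mapsto Nh$. Hence $\nu(Nl)=\nu(l)$, and by Poisson summation
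\begin{equation}\label{poisson}
\sum_{l\in\Z}\nu(Nl)\mathcal J\Bigl(\frac{Nl}{ff'}\Bigr)=\frac1N\sum_{h\neq0}G_f(h)\overline{G_{f'}(h)}\widehat{\mathcal J}\Bigl(\frac hN\Bigr).
\end{equation}
The term $h=0$ is absent because $G_f(0)=0$ if $\chi\neq1$, while $\widehat{\mathcal J}(0)=0$ by Lemma \ref{zero} if $\chi=1$.

By the last statement of Lemma \ref{arch}, $\mathcal J$ is supported on $y\ll\Delta+\Delta'$, and its derivatives satisfy $\mathcal J^{(i)}\ll g^2\Delta^{-1-i}(\Delta/\Delta'+\Delta'/\Delta)^{-A}$. In particular
$$\mathcal J^{(i)}(y)\ll J\Delta^{-i}\Bigl(1+\frac{|y|}\Delta\Bigr)^{-2},\qquad J:=\frac{g^2}{(\Delta\Delta')^{1/2}}\Bigl(\frac\Delta{\Delta'}\Bigr)^{1/12}.$$
By \eqref{gauss}, the right hand side of \eqref{poisson} is therefore
$$\ll\frac{J\Delta}N\sum_{f_1\mid f,\ f_2\mid f'}f_1f_2\sum_{\substack{h\neq0\\ [f_1,f_2]\mid h}}\Bigl(1+\frac{|h|\Delta}N\Bigr)^{-2}\ll J(f,f')(ff')^\eps\min\Bigl(1,\frac N\Delta\Bigr).$$
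Moreover $|\nu(l)|\leq(f,f')$, and $\nu$ is supported on multiples of $(f,f')$. So on the left of \eqref{poisson}, the term $l=0$ is $O(J(f,f'))$ and the other terms contribute $O(J\Delta ff'/N)$. We distinguish whether or not $\Delta f^2\geq N$, that is, $gf\leq X/N$. In both cases these three bounds give
$$\sum_{l\neq0}\nu(Nl)\mathcal J\Bigl(\frac{Nl}{ff'}\Bigr)=-\delta_{gf\leq X/N}\,\nu(0)\mathcal J(0)+O\Bigl(J(f,f')(ff')^{3\eps}\min\Bigl(\frac\Delta N,\frac N\Delta\Bigr)^\eps\Bigr).$$
By \eqref{C} and \eqref{shiu}, the error term contributes to \eqref{sharpsharp} at most
$$(dd')^\eps\LL^{2k-2}\Bigl(\frac X{X'}\Bigr)^{1/12}\sum_{f,f'}\frac{(f,f')(ff')^{4\eps}}{f^{7/4}f'^{\,5/4}}\sum_g\frac{\bb(g)^2}g\min\Bigl(\frac\Delta N,\frac N\Delta\Bigr)^\eps\ll(dd')^\eps\LL^{k^2-2}\Bigl(\frac X{X'}\Bigr)^{1/12}.$$

The terms $l=0$ are what the derivation of \eqref{sharpsharp} gives for $\sigma=1$. Their sum over $gf\leq X/N$ is thus the inner product on $\Gamma_\infty\backslash\HH_3$ of the parts of $\Psi^\sharp$ and $\Psi'^\sharp$ with $c=mq\leq X/N$. We unfold this as in the proof of Lemma \ref{mass} and apply Plancherel in $x_2$. It equals
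$$2\sum_{mq\leq X/N}\ \sumstar_{a\,({\rm mod}\,q)}\int\!\!\int\Theta_{m,a/q}\overline{\Theta'_{m,a/q}}\,dx_2\,d^*y=4\mathcal M.$$
Together with \eqref{unfold} and \eqref{reduce} this proves \eqref{goal}.

\subsection{Completion of the proof}
Let $u,v\leq5\LL$, and put
$$Z(u,v)=N^{-2}e^{(u+v+\max(u,v))/3},\qquad\mathcal K(y)=\int_0^\infty\langle W(\cdot,x),W(\cdot,xe^y)\rangle\frac{dx}x.$$
We apply Parseval to \eqref{spectral}. After moving the contour in \eqref{phi} to $\Re s=0$, Lemma \ref{eis} shows that the Eisenstein series and the oldforms contribute $O(N^{-\delta})$. By \eqref{goal}, its analogue for $X>X'$, and Lemma \ref{mainterm}, we obtain
\begin{equation*}
\begin{split}
\E\,\phi(u)\overline{\phi(v)}={}&\LL^{k^2-1}\sum_{\substack{d^3\leq2e^u\\d'^3\leq2e^v}}\frac{\chi(d)^3\bar\chi(d')^3a(d,d')}{(dd')^{3/2}}\gamma_k\Bigl(\frac{u-3\log d}\LL\Bigr)\mathcal K\Bigl(u-v-3\log\frac d{d'}\Bigr)\\
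&+O\Bigl(\LL^{k^2-1/2}Z(u,v)^{1/2}(1+Z(u,v))^2+\LL^{k^2-2}e^{-|u-v|/12}+N^{-\delta}\Bigr).
\end{split}
\end{equation*}
This gives (a) for $u\leq5\LL$. For larger $u$ the convexity bound $\E|\phi(u)|^2\ll N^{2+\eps}$ suffices.

For (b) we integrate against $V_1(u/\LL)V_2(v/\LL)e^{-it(u-v)}$. By assumption $Z(u,v)\ll e^{(u-c_1\LL)/3+(v-c_2\LL)/3}$ on the support, so the error terms contribute $O(\LL^{k^2-1/2})$. In the main term $\mathcal K$ has compact support. We may therefore replace the arguments of $V_2$ and $\gamma_k$ with $u/\LL$ and integrate over $u\geq0$, $v\in\R$, which changes the double integral by $O(\log2dd')$. Finally, by \eqref{planch} and \eqref{What},
$$\int_\R\mathcal K(y)e^{-ity}dy=\Bigl\|\int_0^\infty W(\cdot,x)x^{it-1}dx\Bigr\|^2=\mathcal H(t),$$
and the sum over $d,d'$ is evaluated by \eqref{ak}. This completes the proof of Theorem \ref{thm3}.

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec6}

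\subsection{The functional equation}
Let $\pi$ be cuspidal of conductor $N$. Then $\pi\times\chi$ has conductor $Nq_0^3$, and its Satake parameters at $N$ have absolute value at most $1$ by \cite[Lemma 1]{BC}. The function $\mathcal G(s)=(L_\infty L_N)(1/2+s,\pi\times\chi)^k$ is holomorphic and non-zero in $\Re s>-1/7$. If $\epsilon_\pi$ is the root number of $\pi\times\chi$, then $(\mathcal G\Lambda)(s)=\epsilon_\pi^k\overline{(\mathcal G\Lambda)(-\bar s)}$. In particular
\begin{equation}\label{fe}
\Lambda(it)=\eta(t)\overline{\Lambda(it)},\qquad|\eta(t)|=1,\qquad\eta'(t)\ll1+\|\mu_\pi\|+|t|.
\end{equation}
The usual contour shift gives $\Lambda(it)=\Lambda_0+\eta(t)\overline{\Lambda_0}$ with
$$\Lambda_0=\int_\R\phi(u)e^{-it(u-u_0)}U_\pi(u-u_0)\,du,\qquad U_\pi(x)=\int_{(2)}\frac{\mathcal G(it+s)}{\mathcal G(it)}e^{s^2-xs}\frac{ds}{2\pi is}.$$
By Stirling's formula,
$$U_\pi(x)-\delta_{x\leq0}\ll(1+\|\mu_\pi\|+|t|)^{O(1)}\min(e^{x/10},e^{-2x}).$$
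Let $B=B_{V_0}$, where $V_0$ is the characteristic function of $[-1,k/2]$. Since $e^{u_0}\ll N^2$, Theorem \ref{thm3}(a) and Minkowski's inequality give
\begin{equation}\label{afe}
\Lambda(it)=B(t)+\eta(t)\overline{B(t)}+\mathcal R(t),\qquad\E|\mathcal R(t)|^2\ll(1+|t|)^{O(1)}\LL^{k^2-1/2}.
\end{equation}
By Theorem \ref{thm3}(b) and \eqref{constants},
\begin{equation}\label{B}
2\,\E|B(t)|^2=g_ka_k(t)\mathcal H(t)\frac{\LL^{k^2}}{(k^2)!}+O(\LL^{k^2-1/2}),\qquad g_3=42,\quad g_4=24024.
\end{equation}
In particular
\begin{equation}\label{upperbound}
\E|\Lambda(it)|^2\ll(1+|t|)^{O(1)}\LL^{k^2}.
\end{equation}

\subsection{The cross term}
We show that
\begin{equation}\label{cross}
\E\,\bar\eta(t)B(t)^2=o(\LL^9)\quad(k=3),\qquad\int_I\E\,\bar\eta(t)B(t)^2dt=o(|I|\LL^{16})\quad(k=4).
\end{equation}
By Theorem \ref{thm3}(b), a suitable real $V\in C_c^\infty(0,k/2)$ makes $\LL^{-k^2}\E|B-B_V|^2$ as small as we wish for large $N$. By Cauchy--Schwarz it therefore suffices to prove \eqref{cross} with $B_V$ in place of $B$, for a fixed such $V$.

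Let $k=3$. We split $V$ into finitely many smooth real pieces $V_i$ supported in $[\alpha_i,2\alpha_i]\cap(0,3/2)$, and consider $\bar\eta B_{V_i}B_{V_j}$ with $\alpha_i\leq\alpha_j$. Put $V_j^*(c)=V_j(3-c)$, and write $V_j(c)=\int\check V_j(y)e^{-iy(c-3/2)}dy$. Then
$$B_{V_j}(t)=\int_\R\check V_j(y)\Lambda\Bigl(it+\frac{iy}\LL\Bigr)dy,\qquad\overline{B_{V_j^*}(t)}=\int_\R\check V_j(y)\overline{\Lambda\Bigl(it+\frac{iy}\LL\Bigr)}dy.$$
So \eqref{fe} and \eqref{upperbound} give $\E|\bar\eta B_{V_j}-\overline{B_{V_j^*}}|^2\ll\LL^7$. Theorem \ref{thm3}(b) applies to $V_i$ and $V_j^*$ with $c_1=\min(2\alpha_i,3/2)$ and $c_2=3-\alpha_j$, because $c_1+2c_2\leq6$. The two supports are disjoint, so there is no main term. Hence $\E\,\bar\eta B_{V_i}B_{V_j}\ll\LL^{17/2}$, as required.

Let $k=4$. For some $\delta>0$, the function $B_V(t)^2$ is a superposition of exponentials $e^{ity}$ with $y\geq\delta\LL$. Choose a Schwartz function $\vartheta_0$ of integral $1$ with $\int\vartheta_0(t)e^{ity}dt=0$ for $|y|\geq\delta$. Put $\vartheta(t)=\LL\vartheta_0(\LL t)$ and $f=\mathbf 1_I\bar\eta$. Then
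$$\int_I\bar\eta(t)B_V(t)^2dt=\int_\R(f-f\ast\vartheta)(t)B_V(t)^2dt.$$
If $t_1,t_2$ are the endpoints of $I$, then \eqref{fe} gives
$$(f-f\ast\vartheta)(t)\ll(1+\|\mu_\pi\|)\Bigl(\frac{\mathbf 1_I(t)}\LL+\sum_{i=1,2}(1+\LL|t-t_i|)^{-2}\Bigr).$$
Since $\E|B_V(t)|^2\ll\LL^{16}$ uniformly in $t$, the average over $\pi$ is $O(\LL^{15})=o(|I|\LL^{16})$. This proves \eqref{cross}.\\

\textbf{Remark:} For $k=4$ at a single point $t$, the first argument pairs pieces at $c$ and $4-c'$ with $c\leq c'<2$. Theorem \ref{thm3} covers them only if $2-c\geq2(2-c')$. The remaining pairs are the only reason for the average over $I$.

\subsection{Removing the weights}
By \eqref{afe}, \eqref{B} and \eqref{cross}, $\E|\Lambda(it)|^2$ has the main term in \eqref{B}, pointwise for $k=3$ and on average over $I$ for $k=4$. It remains to replace the spectral weight with the characteristic function of $\Omega$.

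For $k=4$ we may subdivide $I$ and pass to a subsequence, so that $I$ shrinks to a point $t_0$ while still $|I|\LL\to\infty$. For $k=3$ let $t_0=t$. Choose $w$ with $\tilde w(it_0)\neq0$. Let $Y(\pi)$ be $|L(1/2+it_0,\pi\times\chi)|^6$, respectively the mean of $|L(1/2+it,\pi\times\chi)|^8$ over $I$, divided by $g_ka_k(t_0)\LL^{k^2}/(k^2)!$. The Euler factor at $N$ is $1+O(N^{-1/2})$, and $P_\mu(it)/P_\mu(it_0)=1+O(|t-t_0|)$ uniformly in $\mu\in\mathcal U$. So we have proved
\begin{equation}\label{weak}
\sum_\pi\omega_\pi h(\mu_\pi)Y(\pi)\longrightarrow\int_{i\mathfrak a^*}h(\mu)\,d_{\rm pl}\mu
\end{equation}
for every function $h_F(\mu)=|\hat F(\mu)P_\mu(it_0)|^2$. By \eqref{planch} and Lemma \ref{eis}, the same holds for $Y=1$.

By polarization, \eqref{weak} holds for $h_Fh_1$ whenever $h_1$ is the spherical transform of a smooth compactly supported function. By Stone--Weierstra{\ss}, these transforms are uniformly dense in the Weyl group invariant continuous functions on $\mathcal U$ vanishing at infinity. As $Y\geq0$, \eqref{weak} extends to $h_Fh_1$ for all such continuous $h_1$. At each point of $\mathcal U$ some $h_F$ is non-zero. A partition of unity therefore gives \eqref{weak} for all invariant continuous $h$ of compact support, and hence for the characteristic function of $\Omega$. Dividing by the case $Y=1$, we obtain Theorem \ref{thm1} and the first part of Theorem \ref{thm2}.

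Finally, by \eqref{B} the same argument applies to $Y(\pi)=2|B(t_0)|^2/|P_{\mu_\pi}(it_0)\tilde w(it_0)|^2$, normalized in the same way. We have $|\Lambda|\leq2|B|+|\mathcal R|$ by \eqref{afe}. The term $\mathcal R$ is negligible, since the characteristic function of $\Omega$ is bounded on $\mathcal U$ by a finite sum of functions $h_F$. This proves \eqref{twice}.

\end{document}
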